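\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Ci}{{\mathcal{C}}^{\infty}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Esp}{{\mathbb{E}}}
\newcommand{\hb}{{\hbar}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Si}{\Sigma}
\newcommand{\bigo}{\mathcal{O}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Ph}{\mathcal{P}}
\newcommand{\Ko}{\mathcal{K}}
\newcommand{\Al}{\mathcal{A}}
\newcommand{\Ne}{\mathcal{N}}
\newcommand{\Cu}{\mathcal{Q}}
\newcommand{\Wi}{\mathcal{E}}

\title{Quantum unique ergodicity for almost all Anosov systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

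\begin{document}
\maketitle

\begin{abstract}
We prove quantum unique ergodicity for almost every smooth Hamiltonian perturbation of an Anosov map of a compact symplectic manifold, in Berezin-Toeplitz quantization. The same argument proves the Rudnick-Sarnak conjecture for almost every negatively curved metric in any conformal class of a closed manifold. The perturbation is a single smooth function, independent of the semiclassical parameter, and the result concerns all the eigenfunctions.
\end{abstract}

Berezin-Toeplitz theory attaches to a compact prequantized symplectic manifold a sequence of finite dimensional Hilbert spaces, together with a symbolic calculus \cite{BoGu}, \cite{Ch}. Symplectic maps are then represented by unitary matrices, and a basic question is how the dynamics of a map is reflected in the eigenvectors. When the map is ergodic, most eigenvectors equidistribute \cite{Ze}. One speaks of {\em quantum unique ergodicity} when all of them do. Rudnick and Sarnak \cite{RuSa} conjectured that this holds for the Laplacian of every closed manifold of negative curvature. For Anosov maps it fails in special examples \cite{FNB}, \cite{Ke}, and it is expected to be the typical behaviour.

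The difficulty is that the correspondence principle stops at the Ehrenfest time, which is of order $|\log \hb|$. At later times the propagator is a sum over exponentially many trajectories, and one needs to know that they do not interfere constructively. We prove such a statement for almost every Anosov system, up to any fixed multiple of the Ehrenfest time, and we show that it implies quantum unique ergodicity. The proof uses only a symbolic calculus with uniform remainders and a family of coherent states. So it applies to Toeplitz operators and to the Laplacian at once.

\section{Statement of the results}

Our systems depend on a real function $u$ on a closed connected Riemannian manifold $Y$. Let $(e_i)_{i \geqslant 1}$ be a real orthonormal basis of Laplace eigenfunctions of $Y$, ordered by eigenvalue. Choose positive numbers $\alpha_i$ such that, for any $N>0$ and $\eta>0$,
\begin{equation} \label{eq:weights}
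 \exp(-i^{\eta}) \leqslant \alpha_i \leqslant i^{-N} \qquad \text{when $i$ is large.}
\end{equation}
An example is $\alpha_i = c \exp ( - \log^2 i)$ with $c>0$. Choose also $u_0 \in \Ci(Y,\R)$, and set
\begin{equation} \label{eq:random}
 u = u_0 + \sum_{i\geqslant 1} \zeta_i f_i , \qquad f_i = \alpha_i e_i ,
\end{equation}
where the $\zeta_i$ are independent and uniform in $[-1,1]$. The series converges in $\Ci(Y)$. The words {\em almost every $u$} refer to this law, for any choice of $u_0$ and $(\alpha_i)$. Since $u_0$ is arbitrary and $c$ can be small, a property of almost every $u$ holds on a dense subset of $\Ci(Y,\R)$.

\subsection*{Quantum maps}

Let $M$ be a compact connected symplectic manifold of dimension $2n$, with a prequantum bundle $L$ and a compatible almost complex structure. Let $\Hi_k \subset \Ci(M,L^k)$ be the quantum spaces constructed by Charles in \cite{Ch}, let $\Pi_k$ be the corresponding projectors, and set $T_k(f) = \Pi_k f \Pi_k$. For a K\"ahler manifold one can take the spaces of holomorphic sections.

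Let $\varphi_0$ be a symplectomorphism of $M$ and $(U_k^0)$ a quantization of $\varphi_0$. By this we mean unitary operators of $\Hi_k$ such that $A \mapsto (U_k^0)^{-1} A U_k^0$ preserves the algebra of Toeplitz operators and its bounded subsets (cf. Section \ref{sec:calculus}), and acts on principal symbols by composition with $\varphi_0$. Such operators are constructed in \cite{Ze} for maps which lift to $L$. The quantum cat maps of tori are the basic examples.

Take $Y = M \times \R/\Z$. A function $u$ on $Y$ is a time dependent Hamiltonian $(u_\tau)$, with flow $\Phi_u^\tau$. Let $G_k^\tau$ solve $\frac{i}{k} \partial_\tau G_k^\tau = T_k(u_\tau) G_k^\tau$ with $G_k^0 = \operatorname{id}$. The perturbed map and its quantization are
$$ \varphi_u = \Phi_u^1 \circ \varphi_0, \qquad U_k(u) = G_k^1 U_k^0 .$$
We denote by $\mu_u$ the Liouville probability measure, which here does not depend on $u$.

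\begin{theo} \label{theo:maps}
For almost every $u$ such that $\varphi_u$ is Anosov, the following holds. For any sequence of normalized eigenvectors $\psi_k$ of $U_k(u)$ and any $f \in \Ci(M)$,
$$ \langle T_k(f) \psi_k , \psi_k \rangle \longrightarrow \int_M f \, d\mu_u \qquad \text{ as } k \rightarrow \infty .$$
\end{theo}

\subsection*{Laplace eigenfunctions}

Let $(X,g)$ be a closed connected Riemannian manifold of dimension $n \geqslant 2$ and take $Y=X$. Let $\Delta_u \geqslant 0$ be the Laplacian of $e^{2u}g$, and let $\mu_u$ be its Liouville probability measure on the cosphere bundle.

\begin{theo} \label{theo:laplace}
For almost every $u$ such that $e^{2u}g$ has negative sectional curvature, or more generally has an Anosov geodesic flow, the following holds. For any sequence of normalized eigenfunctions $\psi_j$ of $\Delta_u$ with eigenvalues tending to infinity, and any classical pseudodifferential operator $B$ of order $0$,
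$$ \langle B \psi_j , \psi_j \rangle \longrightarrow \int \sigma(B) \, d\mu_u .$$
\end{theo}

In particular, every negatively curved metric is a $\Ci$ limit of conformal metrics which satisfy the Rudnick-Sarnak conjecture.

\subsection*{Long time averages}

We refer to the two situations as cases (M) and (L), and we say that $u$ is Anosov when the corresponding map or flow is. In case (M), an observable $B$ is a Toeplitz operator, $\Wi_k = \Hi_k$, and $t$ is an integer. In case (L), an observable is a classical pseudodifferential operator of order $0$, and $\Wi_k$ is the spectral subspace of $\sqrt{\Delta_u}$ for $[k,2k]$. The time average of $B$ is respectively
$$ B_t = \frac{1}{t} \sum_{j=0}^{t-1} U_k(u)^{-j} B\, U_k(u)^{j}, \qquad B_t = \frac{1}{t} \int_0^t e^{i\tau \sqrt{\Delta_u}} B e^{-i\tau \sqrt{\Delta_u}} \, d\tau .$$

\begin{theo} \label{theo:average}
For almost every Anosov $u$, for any observable $B$ and any sequence $(t_k)$ such that $t_k / \log k \rightarrow \infty$,
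$$ \sup_{\psi \in \Wi_k, \; \|\psi\|=1} \Bigl| \langle B_{t_k} \psi, \psi \rangle - \int \sigma(B) \, d \mu_u \Bigr| \longrightarrow 0 .$$
\end{theo}

For an eigenvector, $\langle B_t \psi, \psi\rangle = \langle B \psi, \psi \rangle$. So Theorems \ref{theo:maps} and \ref{theo:laplace} follow.

\begin{rem}
The same deduction applies to normalized vectors of $\Wi_k$ which are eigenvectors of $U_k(u)$ or $\sqrt{\Delta_u}$ up to an error $o(1/\log k)$. This width is optimal. Indeed, on a negatively curved surface and for any $\ep>0$, there are quasimodes of width $\ep/\log k$ with a positive mass on a closed geodesic \cite{EsNo}. \qed
\end{rem}

The proof has three steps. First, a subharmonicity argument bounds the time average of a self-adjoint operator $A$ in terms of the growth of $(Ue^{zA})^t$, for small complex $z$. A loss of a fixed power of $k$ is allowed in this growth.

Second, we write this damped propagator as an integral over paths. Two paths with different traces in $Y$ have actions which depend differently on $u$, so their contributions are orthogonal on average.

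Third, a path has length $\bigo(\log k)$, and its trace, known with a precision $(\log k)^{-\kappa}$, determines its itinerary up to few choices. So the mean square of the propagator is essentially the sum of the squares of the contributions. This sum is a classical quantity, governed by a topological pressure.

\subsection*{Comparison with other works}

Quantum unique ergodicity was proved for joint eigenfunctions of Hecke operators by Lindenstrauss \cite{Li} on compact arithmetic surfaces, and by Kurlberg and Rudnick \cite{KuRu} for cat maps. For general Anosov systems, the known constraints on semiclassical measures are entropy bounds \cite{An}, \cite{AnNo} and, for surfaces, full support \cite{DJN}. To our knowledge, no closed negatively curved manifold was known to satisfy the conclusion of Theorem \ref{theo:laplace}. Our method does not decide the conjecture for a given metric, for instance one of constant curvature. In Theorem \ref{theo:maps}, ``almost every'' cannot be replaced by ``every'' \cite{FNB}, \cite{Ke}.

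Chatterjee and Galkowski \cite{ChGa} obtained quantum unique ergodicity after a small random perturbation of the Laplacian, but their perturbed operator is not differential. Perturbations depending on $\hb$ have been used to study the propagation of given initial states \cite{EsRi}, \cite{InVo}.

Several ingredients have earlier sources. Lemmas \ref{lem:tube} and \ref{lem:sharp} together are a version of Anantharaman's hyperbolic dispersion estimate \cite{An}, \cite{AnNo}, \cite{NoZw}. We prove it because we need it for absolute values of kernels and uniformly in $u$. Discarding the off-diagonal pairs of trajectories is Berry's diagonal approximation \cite{Be}. Rigorous forms of it appear for transfer operators of partially expanding systems in \cite{Ts}, \cite{FaWe} and, with a random roof function, in \cite{Go}. Lemma \ref{lem:hopf} is a variant of the interpolation argument in \cite{SBT}.

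\subsection*{Outline of the paper}

Section \ref{sec:prelim} recalls the semiclassical tools. Section \ref{sec:paths} is purely classical and contains the counting lemmas. In Section \ref{sec:kernel} we estimate the kernel of the damped propagator over a fixed time. The diagonal approximation is proved in Section \ref{sec:diag}, and Theorem \ref{theo:average} in Section \ref{sec:end}.

\section{Semiclassical preliminaries} \label{sec:prelim}

Set $\hb = 1/k$. The $\mathcal{C}^l$ norms of the $e_i$ grow polynomially, so $\sum_i \|f_i\|_{\mathcal{C}^l}$ is finite for every $l$. Hence the functions (\ref{eq:random}) with $|\zeta_i| \leqslant 3$ form a compact subset $\Cu$ of $\Ci(Y)$. All the estimates of this section are uniform for $u \in \Cu$.

\subsection{Symbolic calculus} \label{sec:calculus}

In case (M), the phase space is $\Ph = M$, $\Op = T_k$, and $\Psi$ is the algebra of Toeplitz operators. In case (L), $\Ph = T^*X$ and all operators act on half-densities, so that the Hilbert space does not depend on $u$. Then $\Op$ is a semiclassical quantization which sends real symbols to symmetric operators. The algebra $\Psi$ is generated by the identity and the compactly microlocalized pseudodifferential operators with classical symbol.

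In both cases an element $A$ of $\Psi$ has an expansion $\sum \hb^l \Op(a_l)$ in operator norm, with principal symbol $\sigma(A) = a_0$. A subset of $\Psi$ is {\em bounded} if each $a_l$ stays in a bounded subset of $\Ci$ and the remainders are uniform. In case (L) we also require the microsupports to stay in a compact set. We have
\begin{equation} \label{eq:product}
 \Op(f) \Op(f') = \sum_{l<N} \hb^l \Op( B_l(f,f')) + \bigo(\hb^N)
\end{equation}
uniformly on bounded sets. Here $B_l$ is bidifferential of total order at most $2l$, $B_0(f,f') = ff'$, and $B_1(f,f') - B_1(f',f) = i\{f,f'\}$. This is proved in \cite{Ch} for case (M), and in \cite{Zw} for case (L). The last formula fixes our sign convention for Poisson brackets.

By solving transport equations and using Duhamel's formula, one deduces from (\ref{eq:product}) two standard facts. First, $e^{zA} \in \Psi$ for $A \in \Psi$ and $z \in \C$. Second, Egorov's theorem holds to all orders on bounded time intervals. Both facts hold uniformly on bounded sets and with smooth dependence on parameters.

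\subsection{The propagators}

In case (M) let $U(u) = U_k(u)$, and for $x \in M$ define the curve $\gamma_x(\tau) = ( \Phi_u^\tau ( \varphi_0 x), \tau)$ of $Y$, where $\tau \in [0,1]$.

In case (L) choose $F \in \Ci_0(\R_{>0},\R)$ equal to the square root on $[1/16,16]$. By functional calculus \cite{Zw}, $H(u) = F(\hb^2 \Delta_u)$ belongs to $\Psi$ and depends smoothly on $u$. Set $U(u)^\tau = e^{-i \tau H(u)/\hb}$. On $\Wi_k$ this is $e^{-i\tau\sqrt{\Delta_u}}$. Let $\varphi_u^\tau$ be the Hamiltonian flow of $\sigma(H(u))$ and $\varphi_u = \varphi_u^1$. We write $|x|_u$ for the norm of a covector for the metric $e^{2u}g$, and we only use the region $1/4 < |x|_u < 4$. There, $\varphi_u^\tau$ is the homogeneous geodesic flow. We let $\gamma_x(\tau)$, $\tau\in [0,1]$, be the projection of $\varphi_u^\tau (x)$ to $Y = X$.

In both cases, $A \mapsto U(u)^{-1} A U(u)$ preserves $\Psi$ and its bounded subsets, and composes principal symbols with $\varphi_u$. Let $\partial_e$ be the derivative with respect to $u$ in the direction $e \in \Ci(Y,\R)$. By Duhamel's formula and Egorov's theorem, $i \hb\, U(u)^{-1} \partial_e U(u)$ belongs to $\Psi$, and its principal symbol is
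\begin{equation} \label{eq:variation}
 \int_0^1 e(\gamma_x(\tau)) \, d\tau \quad \text{in case (M)}, \qquad - |x|_u \int_0^1 e(\gamma_x(\tau)) \, d\tau \quad \text{in case (L)}.
\end{equation}
This operator and each of its derivatives in the direction $e$ stay bounded in $\Psi$ when $e$ stays bounded in $\Ci(Y)$.

\subsection{Coherent states}

Let $\nu$ be the Liouville measure of $\Ph$ divided by $(2\pi\hb)^n$.

\begin{lemme} \label{lem:coherent}
There are vectors $c_x^1, \ldots, c_x^r$, indexed by $x \in \Ph$, with the following properties. We view $c_x$ as a linear map defined on $\C^r$. The estimates are uniform for $x$ in a compact set and for operators in a bounded set.
\begin{enumerate}
\item[(i)] $\|c_x\| = \bigo(1)$ and $\int c_x c_x^* \, d\nu \leqslant \operatorname{id}$, with equality in case (M). In case (L), $A = \int_{\Ko'} c_x c_x^* A \, d\nu + \bigo(\hb^\infty)$ if $A$ is microlocalized in the interior of the compact set $\Ko'$.
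\item[(ii)] If $N$ of the operators $A_1, \ldots, A_l \in \Psi$ have a principal symbol vanishing at $x$, then $A_1 \cdots A_l \, c_x = \bigo( \hb^{N/2})$.
\item[(iii)] To each $c_x^\beta$ is attached a system of linear Darboux coordinates $(q,p)$ of $T_x\Ph$, staying in a compact set of such systems. If $\sigma(A)(x) = 0$ and $d_x \sigma(A)$ is a linear combination of the $q_j + i p_j$, then $A c_x^\beta = \bigo(\hb)$.
\end{enumerate}
\end{lemme}

\begin{proof}
In case (L), take finitely many charts and real functions $\chi_\beta$ supported in them with $\sum \chi_\beta^2 = 1$. Let $c_x^\beta$ be $\chi_\beta$ times the standard Gaussian wave packet of the chart $\beta$ centered at $x$, and let it be $0$ if $x$ is not above this chart. Then (i) follows from the resolution of the identity by Gaussians in $\R^n$. Property (iii) follows from the annihilation equations of a Gaussian. Also $\Op(f) c_x = \bigo(\hb^{N/2})$ when $f$ vanishes to order $N$ at $x$.

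In case (M), take $r=1$ and $c_x = (2\pi\hb)^{n/2} \Pi_k( \cdot, x)$, after choosing a unit vector of $L_x$. Then (i) is the reproducing property. If $f$ vanishes to order $N$ at $x$, the expansion of the kernel of $\Pi_k$ in \cite[Theorem 1.1]{Ch} gives $\|\Op(f) c_x\| \leqslant \|f c_x\| = \bigo(\hb^{N/2})$.

For (iii) we can therefore assume that $A = T_k(f)$, where $f$ vanishes at $x$ and lies in a fixed finite dimensional space. Then $T_k(f) \Pi_k(\cdot,x)$ is the restriction to $M \times \{x\}$ of the kernel of $\Pi_k [f,\Pi_k]$. This operator lies in the first step of the filtration of \cite[Section 3]{Ch}. By the composition law proved there, its symbol at $x$ is the $(1,0)$ part of $d_xf$. When this part vanishes we gain another factor $\hb^{1/2}$. So (iii) holds in a basis adapted to the almost complex structure. The sign in $q_j+ip_j$ is forced by $\langle [A,A^*] c_x, c_x \rangle \geqslant - \bigo(\hb^2)$.

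In both cases, (\ref{eq:product}) shows that the coefficient of $\hb^j$ in the expansion of $A_1 \cdots A_l$ vanishes to order $N-2j$ at $x$. This proves (ii).
\end{proof}

\section{Counting paths} \label{sec:paths}

Fix an Anosov parameter $u_*$ and write $\varphi_* = \varphi_{u_*}$.

In case (M), set $\Si = \Ko = \Ko_0 = M$. The times in $\varphi^\tau$ are then integers, and integrals along orbits are sums.

In case (L), let $\Si = (T^*X \setminus 0)/\R_{>0}$, on which the geodesic flows act, and set
$$ \Ko = \{ \tfrac12 \leqslant |x|_{u_*} \leqslant 3\}, \qquad \Ko_0 = \{ \tfrac23 \leqslant |x|_{u_*} \leqslant \tfrac52 \} .$$

We denote by $\bar x \in \Si$ the class of $x \in \Ko$, and by $d$ Riemannian distances on $\Ph$ and $\Si$. We also fix a real function $a \in \Ci(\Si)$.

We will choose a large integer $T$. {\em The letter $C$ always denotes a constant which does not depend on $T$.} This is the essential bookkeeping in the proof: a loss of a factor $C$ at each step of duration $T$ will be harmless.

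\subsection{Hyperbolicity} \label{sec:hyp}

In case (M) set $d^\perp = d$. In case (L), let $d^\perp(y,y')$ be the minimum of $d(\varphi_u^\theta y, y')$ over $|\theta| \leqslant \ep_1$, with $\ep_1$ small and fixed. In a flow box, $d^\perp$ is comparable to the distance between the transverse coordinates of nearby points.

There exist $\ep_0>0$, $\lambda \in (0,1)$ and $C$ such that the following holds for $\varphi = \varphi_u$, with $u$ close to $u_*$.
\begin{enumerate}
\item[(H1)] If $d(y,y') = \eta \leqslant 5\ep_0$, there is $y''$ such that $d(\varphi^\tau y'', \varphi^\tau y) \leqslant C\eta$ for $\tau \leqslant 0$, and $d(\varphi^\tau y'', \varphi^\tau y') \leqslant C\eta$ for $\tau \geqslant 0$.
\item[(H2)] If $d(\varphi^\tau y, \varphi^\tau y') \leqslant 5\ep_0$ for $0 \leqslant \tau \leqslant \tau_1$, there is $\theta$, with $|\theta| \leqslant C d(y,y')$ and $\theta=0$ in case (M), such that for $0 \leqslant \tau \leqslant \tau_1$
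$$ d( \varphi^{\tau+\theta} y, \varphi^\tau y') \leqslant C \lambda^\tau d^\perp(y,y') + C \lambda^{\tau_1-\tau} d^\perp( \varphi^{\tau_1} y, \varphi^{\tau_1} y') .$$
\end{enumerate}
Both statements express the local product structure, whose constants are locally uniform in the system \cite{KaHa}. One joins the two points by a stable arc, an unstable arc and an orbit arc, and follows these arcs in time.

Let $J(y)$ be the unstable Jacobian of $\varphi_*^T$ at $y$, and let $S(y) = \int_0^T a(\varphi_*^\tau y) \, d\tau$. Let $D(y,\eta)$ be the set of $y'$ such that $d(\varphi_*^\tau y, \varphi_*^\tau y') \leqslant \eta$ for $0 \leqslant \tau \leqslant T$. We use three classical results \cite{Bo}, \cite{BoRu}, valid if $\ep_0$ is small enough.
\begin{itemize}
\item The oscillations of $\log J$ and $S$ on $D(y,5\ep_0)$ are at most $C$.
\item The volumes of $D(y, \ep_0/2)$ and $D(y,5\ep_0)$ lie between $C^{-1} J(y)^{-1}$ and $C J(y)^{-1}$.
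\item Let $P(s)$ be the topological pressure of $2sa$ minus the logarithmic unstable Jacobian. Then $P(0) = 0$ and $P'(0) = 2 \int a \, d\mu_{u_*}$, because $\mu_{u_*}$ is the unique equilibrium state at $s=0$.
\end{itemize}

Let $\Al \subset \Si$ be a maximal $(T,\ep_0)$-separated set for $\varphi_*$. Choose a Borel partition $(D_y)_{y \in \Al}$ of $\Si$ with $D_y \subset D(y,\ep_0)$. The sets $D(y,\ep_0/2)$, $y \in \Al$, are disjoint. Comparing volumes, we get
\begin{equation} \label{eq:doubling}
 \# \{ y \in \Al \; ; \; D_y \cap D(y', 3\ep_0) \neq \emptyset \} \leqslant C, \qquad \forall y' \in \Si .
\end{equation}
By the definition of the pressure,
\begin{equation} \label{eq:pressure}
 Z(s) := \sum_{y \in \Al} J(y)^{-1} e^{2 s S(y)} \quad \text{ satisfies } \quad \limsup_{T \rightarrow \infty} \frac{1}{T} \log Z(s) \leqslant P(s) .
\end{equation}

Once $T$ is chosen, we let $\Ne$ be a $\mathcal{C}^3$ ball centered at $u_*$. We take it so small that for $u \in \Ne$:
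\begin{itemize}
\item (H1) and (H2) hold, and in case (L), $|u-u_*| \leqslant 1/100$;
\item $d( \varphi_u^\tau y, \varphi_*^\tau y) \leqslant \ep_0/2$ for $y \in \Si$ and $0 \leqslant \tau \leqslant T$;
\item the integral of $a$ along an orbit of length $T$ of $\varphi_u$ differs from $S$ by at most $1$;
\item on $\Ko$, the singular values of $d\varphi_u^T$ and $d\varphi_*^T$ agree up to a factor $2$.
\end{itemize}

\subsection{Paths and words}

Until the end of Section \ref{sec:diag}, we fix $K \geqslant 1$, $u \in \Ne \cap \Cu$ and $x_0 \in \Ko_0$, and we set
$$ \varphi = \varphi_u, \qquad m = \lceil K \log k \rceil, \qquad t = mT .$$
We assume that $k$ is larger than a threshold which depends on $T$ and $K$, but not on $u$ or $x_0$.

A {\em path} is a sequence $p = (x_1, \ldots, x_m)$ of $\Ph$ such that
$$d(x_{j+1}, \varphi^T x_j) \leqslant \hb^{1/4}, \qquad 0 \leqslant j < m .$$
In case (L), $|x_j|_u$ changes by $\bigo(m\hb^{1/4})$ along a path, so paths stay in a compact subset of the interior of $\Ko$. The {\em word} of $p$ is the element $w(p) = (w_0, \ldots, w_{m-1})$ of $\Al^m$ such that $\bar x_j \in D_{w_j}$. We integrate over paths with the measure $dp = d\nu(x_1) \cdots d\nu(x_m)$. The distance to the graph of $\varphi^T$ is measured by
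$$ \rho(x,x') = \min_{y \in \Ph} \bigl( d(x,y) + d( \varphi^T y, x') \bigr) \leqslant d( \varphi^T x, x') .$$

\begin{lemme} \label{lem:tube}
If $T$ is large enough, then for any $w \in \Al^m$,
$$ \int_{w(p) = w} \; \prod_{j=0}^{m-1} \bigl( 1 + \hb^{-1/2} \rho(x_j,x_{j+1}) \bigr)^{-4n-2} \, dp \leqslant k^n C^m .$$
\end{lemme}

\begin{proof}
Given positive integers $r_0, \ldots, r_{m-1}$, let $\Omega$ be the set of paths with word $w$ such that $r_j - 1 \leqslant \hb^{-1/2} \rho(x_j,x_{j+1}) < r_j$ for all $j$. Since $\sum r^{-2}$ converges, it suffices to prove that the measure of $\Omega$ is at most $k^n C^m \prod r_j^{4n}$.

Let $p, p' \in \Omega$ and set $\delta_j = d^\perp( \bar x_j, \bar x_j')$. Choose $y_j$ and $y_j'$ realizing the minima which define $\rho(x_j,x_{j+1})$ and $\rho(x'_j,x'_{j+1})$. As the two paths have the same word, the orbits of $\bar y_j$ and $\bar y_j'$ are $4\ep_0$-close on $[0,T]$. The jump from $\varphi^T y_{j-1}$ to $y_j$ is at most $(r_{j-1}+r_j) \sqrt{\hb}$, and the same holds for $p'$. Remove these two jumps with (H1), and apply (H2) at the middle of the resulting orbits of length $2T$. We obtain
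\begin{equation} \label{eq:transverse}
 \delta_j \leqslant C \lambda^T ( \delta_{j-1} + \delta_{j+1}) + C (r_{j-1} + r_j) \sqrt{\hb}, \qquad 0 < j < m .
\end{equation}
Next apply (H2) at the end of the orbits of $\bar y_j$ and $\bar y'_j$. In case (L) use also that $|x|_u$ is conserved. This gives
\begin{equation} \label{eq:neutral}
 d( x_{j+1}, x'_{j+1}) \leqslant C \bigl( d(x_j,x_j') + \delta_{j+1} + r_j \sqrt{\hb} \bigr) .
\end{equation}
We take $T$ so large that $C \lambda^T \leqslant 1/4$ in (\ref{eq:transverse}).

For each $j$, the word $w$ confines $\bar x_j$ to a ball of radius $3\ep_0$. Choose a chart of $\Ph$ containing the possible points $x_j$, with uniform Lipschitz constants. In case (L) we take for coordinates $2n-2$ transverse coordinates of a flow box of $\Si$, the time in this box, and $|x|_u$. In case (M) all the coordinates are called transverse. Cut each chart into cubes of side $\sqrt{\hb}$, labelled by $\Z^{2n}$.

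Let $\Lambda$ be a large integer, independent of $T$, and set $\Lambda_j = \Lambda (r_{j-1} + r_j)$. The {\em signature} of $p$ consists of the label of $x_m$ and of the labels of $x_j$ modulo $\Lambda_j$, for $0<j<m$. We claim that two paths $p,p' \in \Omega$ with the same signature have the same labels.

For each $j$ there are two possibilities. Either the transverse parts of the labels agree, and then $\delta_j \leqslant C \sqrt{\hb}$. Or they differ, and then $0<j<m$ and $\delta_j \geqslant (\Lambda_j - 1) \sqrt{\hb}/C$. Suppose that the second possibility occurs. If $\Lambda$ is large, it occurs at an index $j$ where $\delta_j$ is maximal. At this index, (\ref{eq:transverse}) gives $\delta_j \leqslant 2C(r_{j-1}+r_j) \sqrt{\hb}$, which is a contradiction for large $\Lambda$. So $\delta_j \leqslant C\sqrt{\hb}$ for every $j$.

Now $x_0$ is common to $p$ and $p'$. If $x_j$ and $x_j'$ lie in the same cube, then $d(x_{j+1},x'_{j+1}) \leqslant C r_j \sqrt{\hb}$ by (\ref{eq:neutral}). For large $\Lambda$, the labels at $j+1$, being congruent, are then equal. The claim follows by induction.

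There are at most $C k^n \prod_j \Lambda_j^{2n} \leqslant k^n C^m \prod_j r_j^{4n}$ signatures, and each cube has $\nu$-measure at most $C$. This concludes the proof.
\end{proof}

\subsection{The trace of a path}

The {\em trace} $\Gamma(p) \subset Y$ of a path is the union of the $t$ curves $\gamma_{\varphi^l x_j}$, for $0 \leqslant j < m$ and $0 \leqslant l < T$. Set $\delta = t^{-\kappa}$. We call two paths {\em neighbours}, and write $p \sim p'$, if the Hausdorff distance between their traces is at most $\delta$.

\begin{lemme} \label{lem:neighbours}
If $\kappa$ is large enough, depending on $T$, the neighbours of any given path have at most $C^m$ different words.
\end{lemme}

\begin{proof}
Fix $p$. We first construct a set $\Theta \subset \Si$ of at most $Ct$ points with the following property. For any $p' \sim p$ and any $j<m$, there is $y \in \Theta$ such that
\begin{equation} \label{eq:follow}
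 d( \varphi^\tau \bar x_j' , \varphi^\tau y) \leqslant \ep_0 + C t \delta e^{C\tau}, \qquad \forall \tau \geqslant 0 .
\end{equation}

In case (M), let $\Theta$ be the set of the points $\varphi^l x_i$, with $i<m$ and $l<T$. The point $\gamma_{x_j'}(1/2)$ is $\delta$-close to some $\gamma_y(\tau)$ with $y \in \Theta$. The second coordinate of $Y$ forces $|\tau - 1/2| \leqslant C\delta$. So $d(x_j',y) \leqslant C \delta$, and (\ref{eq:follow}) follows.

In case (L), fix a length $\tau_0 \leqslant 1$, small compared with the injectivity radius. Cut $\Gamma(p)$ into at most $Ct$ geodesic arcs of length at most $\tau_0$. The $\delta$-neighbourhoods of these arcs cover $\gamma_{x_j'}([0,\tau_0])$. So one of them contains $\gamma_{x_j'}(\tau_1)$ and $\gamma_{x_j'}(\tau_2)$ with $\tau_2 - \tau_1 \geqslant 1/(Ct)$. The direction of the short geodesic joining two points at distance $\eta$ is a $C/\eta$-Lipschitz function of these points. Hence $\varphi^{\tau_1} \bar x_j'$ is within $Ct\delta$ of one of the two directions of this arc at some point. It follows that
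$$ d \bigl( \bar x_j', \varphi^\theta( \pm \bar x_i) \bigr) \leqslant C t \delta \qquad \text{ for some } i<m \text{ and } |\theta| \leqslant T+1 .$$
Rounding $\theta$ to a multiple of a small constant moves the whole orbit by at most $\ep_0$. We let $\Theta$ be the set of the points $\varphi^\theta(\pm \bar x_i)$ with rounded $\theta$.

Now let $\ell = \lceil \log t \rceil$. Then $e^{C(\ell+1) T}$ is bounded by a power of $t$, and we choose $\kappa$ so that $t \delta e^{C (\ell+1) T} \rightarrow 0$. The jumps of $p'$ are at most $\hb^{1/4}$, so their effect over $\ell$ steps tends to $0$ too. By (\ref{eq:follow}) and the choice of $\Ne$, we get
$$ \bar x'_{j+l} \in D( \varphi^{lT} y, 3 \ep_0), \qquad 0 \leqslant l < \min(\ell,m-j) .$$
By (\ref{eq:doubling}), there are at most $Ct \cdot C^\ell \leqslant C (eC)^\ell$ possibilities for any block of $\ell$ consecutive letters of $w(p')$. The word consists of $\lceil m/\ell \rceil$ blocks, and $\ell \leqslant m$. The result follows.
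\end{proof}

We fix such a $\kappa$. For $e \in \Ci(Y,\R)$ and $x \in \Ko$, let $h_e(x)$ be the sum of the values of the symbol (\ref{eq:variation}) at the points $\varphi^l x$, $0\leqslant l<T$. For a path, set $h_e(p) = \sum_{j<m} h_e(x_j)$. This is the variation of the action of $p$ in the direction $e$.

\begin{lemme} \label{lem:separation}
There is an integer $I$, independent of $u$ and $x_0$ and bounded by a power of $t$, with the following property. If $p$ and $p'$ are not neighbours, then $|h_{f_i}(p) - h_{f_i}(p')| \geqslant \hb^{1/12}$ for some $i \leqslant I$.
\end{lemme}

\begin{proof}
By (\ref{eq:variation}), $e \mapsto h_e(p)$ is a measure of constant sign, of mass at most $Ct$, supported in $\Gamma(p)$. The curves $\gamma_x$ have bounded speed. So this measure gives a mass at least $\delta/C$ to any ball of radius $\delta/2$ centered on $\Gamma(p)$.

Exchanging the paths if necessary, there is a point of $\Gamma(p')$ at distance more than $\delta$ from $\Gamma(p)$. Let $b \geqslant 0$ be a bump function supported in the ball of radius $\delta$ around this point and equal to $1$ on the ball of radius $\delta/2$. Then $h_b(p) = 0$ and $|h_b(p')| \geqslant \delta/C$.

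Write $b = \sum b_i e_i$. We have $|b_i| \leqslant C$. By Weyl's law and the Sobolev inequality, there is an $N$ depending only on $\dim Y$ such that
$$ \Bigl\| \sum_{i>I} b_i e_i \Bigr\|_\infty \leqslant C I^{-1} \|b\|_{\mathcal{C}^N} \leqslant C I^{-1} \delta^{-N} .$$
Take $I = \lceil t^2 \delta^{-N-1} \rceil$. Then this tail contributes $\bigo(\delta/t)$ to $h_b(p) - h_b(p')$. So $|h_{e_i}(p) - h_{e_i}(p')| \geqslant \delta/(CI)$ for some $i \leqslant I$. Finally $I$ and $1/\delta$ are bounded by powers of $\log k$, and (\ref{eq:weights}) gives $\min_{i \leqslant I} \alpha_i \geqslant \hb^{1/24}$.
\end{proof}

\section{The kernel of the damped propagator} \label{sec:kernel}

In case (M), let $A_u = T_k(a)$. In case (L), extend $a$ homogeneously, choose a real function $\chi \in \Ci_0(T^*X \setminus 0)$ equal to $1$ on $\{1/4 \leqslant |x|_{u_*} \leqslant 4\}$, and set
$$ A_u = \int_0^1 U(u)^{-\tau} \Op( \chi a) U(u)^\tau \, d\tau .$$
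In both cases $A_u$ is a self-adjoint element of $\Psi$, depending smoothly on $u$. For $z \in \C$ with $|z| \leqslant 1$, the damped propagator is
$$ V(u,z) = \bigl( U(u) e^{z A_u} \bigr)^T .$$
It is the product of $U(u)^T$ with an invertible element of $\Psi$, whose principal symbol on $\Ko$ is $\exp( z \int_0^T a \circ \varphi_u^\tau \, d\tau)$. So conjugation by $V(u,z)$ preserves $\Psi$ and composes principal symbols with $\varphi_u^T$.

We now shift $u$ by
$$ v = \sum_{i \leqslant I} v_i f_i, \qquad |v_i| \leqslant \hb^{2/3} .$$
This shift is $\bigo(\hb^{2/3})$ in $\Ci(Y)$. It is too small to move the trajectories at the scale $\sqrt{\hb}$ over the time $T$, but large enough to change their phases. Set $V_v = V(u+v,z)$ and
$$ K_v(x',x) = c_{x'}^* V_v c_x , \qquad x, x' \in \Ko .$$
This is an $r \times r$ matrix. The classical quantities $\varphi$, $\rho$ and $h_e$ still refer to $u$. The estimates below are uniform in $u$, $v$, $z$, $x$, $x'$ and $i$.

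\begin{lemme} \label{lem:rough}
For any $N, N' \geqslant 0$ and $i \leqslant I$,
$$ \bigl| \bigl( i \hb \partial_{v_i} - h_{f_i}(x) \bigr)^N K_v(x',x) \bigr| \leqslant C_{T,N,N'} \, \hb^{N/2} \bigl( 1 + \hb^{-1/2} d( \varphi^T x, x') \bigr)^{-N'} .$$
\end{lemme}

\begin{proof}
Let $W = i \hb V_v^{-1} \partial_{v_i} V_v$. This operator and its $v_i$-derivatives are bounded in $\Psi$. The derivatives of $e^{zA_{u+v}}$ do not contribute to its principal symbol, so by (\ref{eq:variation}) the value of this symbol at $x$ is $h_{f_i}(x) + \bigo(\hb^{2/3})$. By induction,
$$ \bigl( i \hb \partial_{v_i} - h_{f_i}(x) \bigr)^N V_v = V_v R ,$$
where $R$ is a linear combination of products. Each product has $N_0$ factors $W - h_{f_i}(x)$ and some factors $\hb^l \partial_{v_i}^l W$ with $l \geqslant 1$, and $N_0 + \sum (l+1) = N$. Note that $l \geqslant (l+1)/2$.

Let $y = \varphi_{u+v}^T (x)$. Choose a real function $f$, in a fixed bounded set, with $f(y) = 0$ and $f(x') \geqslant d(y,x')/C$, and let $A = \Op(f)$. The symbol of $V_v^{-1} A V_v$ vanishes at $x$. So Lemma \ref{lem:coherent} (ii) gives
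$$ A^l V_v R c_x = \bigo( \hb^{(l+N)/2}), \qquad (A - f(x'))^l c_{x'} = \bigo( \hb^{l/2}) .$$
Expanding $f(x')^{N'} = ( A - (A - f(x')))^{N'}$ by the binomial formula, we obtain
$$ f(x')^{N'} c_{x'}^* V_v R c_x = \bigo( \hb^{(N+N')/2}) .$$
We conclude by using this for $N'$ and for $0$, and noting that $d(y, \varphi^T x) = \bigo(\hb^{2/3})$.
\end{proof}

The next estimate has a constant independent of $T$. For $y \in \Al$, set
$$ \vartheta(y) = J(y)^{-1/2} e^{ \re (z) S(y)} .$$

\begin{lemme} \label{lem:sharp}
For $k$ large enough, any $y \in \Al$ and any $x,x' \in \Ko$ with $\bar x \in D_y$,
$$ |K_v(x',x)| \leqslant C \, \vartheta(y) \bigl( 1 + \hb^{-1/2} \rho(x,x') \bigr)^{-4n-2} .$$
\end{lemme}

\begin{proof}
The numbers $\vartheta(y)$ are bounded below in terms of $T$. So Lemma \ref{lem:rough}, with $N=0$ and $N' = 4n+3$, gives the result when $d(\varphi^T x,x') \geqslant R_T \sqrt{\hb}$, for a suitable $R_T$.

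In the remaining region we argue by compactness. It suffices to prove the inequality in the limit along any sequence $k \rightarrow \infty$, after extracting subsequences. We may assume that $y$ is fixed and that $u$, $z$, $x$, $x'$ converge. Consider one entry $\langle \psi, \psi' \rangle$ of $K_v$, with $\psi = V_v c_x^\beta$ and $\psi' = c_{x'}^{\beta'}$. We may assume that the coordinate systems given by Lemma \ref{lem:coherent} (iii) for these two coherent states converge. By Lemma \ref{lem:coherent} and the choice of $\Ne$,
$$ \|\psi'\| \leqslant C, \qquad \|\psi\| \leqslant C e^{\re(z) S(y)} + o(1) .$$

Choose Darboux coordinates $(\xi_j)$ near the limit of $x'$, whose differentials there form the limit of the system attached to $\psi'$. Cut them off, and set
$$ Q_j = \hb^{-1/2} \bigl( \Op(\xi_j) - \xi_j(x') \bigr), \qquad 1 \leqslant j \leqslant 2n .$$
We may assume that $\hb^{-1/2} ( \xi( \varphi^T x) - \xi(x'))$ has a limit $b \in \R^{2n}$. Let $G$ be the limit of the matrix of $d_x \varphi^T$ in the systems attached to the two coherent states.

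By Lemma \ref{lem:coherent} (ii), applying any fixed product of the $Q_j$ to $\psi$ or $\psi'$ gives a bounded sequence. On such vectors the $Q_j$ satisfy the canonical commutation relations up to $o(1)$. In $L^2(\R^n)$, let $\hat Q$ be the position and momentum operators with Planck constant $1$. Let $g'$ be the standard normalized Gaussian. Let $g$ be its image by a metaplectic operator of $G$, translated by $b$. Each of $g$ and $g'$ is characterized, up to a factor, by $n$ equations which are affine in $\hat Q$. By Lemma \ref{lem:coherent} (iii) and Egorov's theorem, $\psi$ and $\psi'$ satisfy the corresponding equations in $Q$ up to $o(1)$.

Extract again, so that $\|\psi\|$, $\|\psi'\|$ and $\langle R(Q) \psi', \psi \rangle$ converge for every noncommutative polynomial $R$. The limit of $\|R(Q) \psi'\|$ is computed from the commutation relations and the equations of $\psi'$ alone. So it equals $\|R(\hat Q) g'\| \lim \|\psi'\|$. Consequently
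$$ R( \hat Q) g' \longmapsto \lim \, \langle R(Q) \psi', \psi \rangle $$
is a well defined linear form, of norm at most $\lim \|\psi\| \|\psi'\|$. It is the scalar product with some $g'' \in L^2(\R^n)$. The vectors $R(\hat Q) g'$ are dense in the Schwartz space, so $g''$ solves the equations of $g$ in the sense of distributions. Hence $g''$ is a multiple of $g$, and
$$ \lim | \langle \psi, \psi' \rangle | \leqslant C e^{\re(z) S(y)} \, | \langle g, g' \rangle | .$$

Let $\lambda_j^{\pm 1}$, with $\lambda_j \geqslant 1$, be the singular values of $G$. The Cartan decomposition of $G$ reduces the computation of the last factor to one dimensional Gaussian integrals. The result is
$$ | \langle g, g' \rangle |^2 = e^{-\varrho^2} \prod_{j=1}^n \frac{2}{\lambda_j + \lambda_j^{-1}}, \qquad \varrho^2 = \min_{\eta \in \R^{2n}} \bigl( |\eta|^2 + |G\eta + b|^2 \bigr) .$$
The product $\prod \lambda_j$ bounds the expansion of volume by $G$ in any subspace. So $\prod \lambda_j \geqslant J(y)/C$, by the choice of $\Ne$. Finally, test the definition of $\rho$ with the point $x + \sqrt{\hb}\, \eta$, where $\eta$ is the minimizer. This gives $\hb^{-1/2} \rho(x,x') \leqslant C \varrho + o(1)$, and the lemma follows.
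\end{proof}

\section{The diagonal approximation} \label{sec:diag}

Fix a smooth probability density supported in $[-1,1]$. Let $v_1, \ldots, v_I$ be independent, with $\hb^{-2/3} v_i$ distributed according to this density. We denote the expectation by $\Esp_v$. The norm of a map defined on $\C^r$ is here its Hilbert-Schmidt norm.

\begin{prop} \label{prop:diag}
There is a constant $C_0$, depending on $u_*$ and $a$ but not on $T$, such that the following holds for any large $T$ and any $K \geqslant 1$. Uniformly in $u \in \Ne \cap \Cu$, $x_0 \in \Ko_0$ and $|z| \leqslant 1$,
$$ \Esp_v \bigl\| V(u+v,z)^m c_{x_0} \bigr\|^2 \leqslant k^{2n} \bigl( C_0 Z( \re z) \bigr)^m + \bigo(\hb^\infty) .$$
\end{prop}

\begin{proof}
Since $m = \bigo(\log k)$, the $m$-th power of any constant, even one depending on $T$, is bounded by a power of $k$. So it is absorbed by a $\bigo(\hb^\infty)$.

{\em Sum over paths.} By Lemma \ref{lem:coherent} (i) and Lemma \ref{lem:rough}, for any point $x$ of a path,
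$$ V_v c_x = \int_{d(x',\varphi^T x) \leqslant \hb^{1/4}} c_{x'} K_v(x',x) \, d\nu(x') + \bigo(\hb^\infty) .$$
In case (L) we have used that $V_v c_x$ is microlocalized at $\varphi^T x$. Both $\|V_v\|$ and $\int |K_v(x',x)| \, d\nu(x')$ are bounded in terms of $T$. So we can iterate $m$ times:
$$ V_v^m c_{x_0} = \int c_{x_m} K_v(p) \, dp + \bigo(\hb^\infty), \qquad K_v(p) = K_v(x_m,x_{m-1}) \cdots K_v(x_1,x_0) .$$
The set of paths does not depend on $v$. Therefore
$$ \Esp_v \| V_v^m c_{x_0} \|^2 = \iint \Esp_v \, G_v(p,p') \, dp \, dp' + \bigo(\hb^\infty), $$
where $G_v(p,p') = \operatorname{tr} \bigl( K_v(p')^* c_{x'_m}^* c_{x_m} K_v(p) \bigr)$.

{\em Pairs which are not neighbours.} For such a pair, let $i$ be given by Lemma \ref{lem:separation}. Set
$$ h = h_{f_i}(p) - h_{f_i}(p'), \qquad \mathcal{D} = i \hb \partial_{v_i} - h .$$
By the Leibniz rule, $\mathcal{D}^l G_v$ is a sum of $(2m)^l$ products. In each of them, at most $l$ of the $2m$ kernels are hit by operators of the form considered in Lemma \ref{lem:rough}. Hence
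$$ | \mathcal{D}^l G_v | \leqslant C_{T,l} \, C_T^m \, m^l \hb^{l/2} \, \omega(p) \, \omega(p'), $$
where $C_T$ does not depend on $l$ and
$$ \omega(p) = \prod_j \bigl( 1 + \hb^{-1/2} d( \varphi^T x_j, x_{j+1}) \bigr)^{-2n-1} .$$
Expand $h^N G_v = ( i \hb \partial_{v_i} - \mathcal{D})^N G_v$ and integrate against the density of $v_i$. Move each $\hb \partial_{v_i}$ onto this density, where it produces a factor $\hb^{1/3}$. Since $|h| \geqslant \hb^{1/12}$, we obtain
$$ | \Esp_v \, G_v(p,p') | \leqslant C_{T,N} \, C_T^m \, \hb^{N/4} \, \omega(p) \, \omega(p') .$$
Now $\int \omega(p) \, dp \leqslant C^m$ and $N$ is arbitrary. So these pairs contribute $\bigo(\hb^\infty)$.

{\em Pairs of neighbours.} Let $\mathfrak{m}(p)$ be the product along $p$ of the bounds of Lemma \ref{lem:sharp}. It does not depend on $v$, and $|G_v(p,p')| \leqslant C \, \mathfrak{m}(p) \, \mathfrak{m}(p')$. By Lemma \ref{lem:tube},
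$$ \int_{w(p) = w} \mathfrak{m}(p) \, dp \leqslant b_w := k^n C^m \prod_{j=0}^{m-1} \vartheta(w_j) .$$
The relation $\sim$ is symmetric, and $2 \leqslant b_w/b_{w'} + b_{w'}/b_w$. So
\begin{align*}
 \iint_{p \sim p'} \mathfrak{m}(p) \mathfrak{m}(p') \, dp \, dp' & \leqslant \int \mathfrak{m}(p) \, b_{w(p)} \Bigl( \int_{p' \sim p} \frac{\mathfrak{m}(p')}{b_{w(p')}} \, dp' \Bigr) dp \\
 & \leqslant C^m \sum_{w \in \Al^m} b_w^2 .
\end{align*}
In the last step we used Lemma \ref{lem:neighbours}: the inner integral involves at most $C^m$ words, and each contributes at most $1$. The sum over $\Al^m$ factorizes, and $\sum_{y\in \Al} \vartheta(y)^2 = Z(\re z)$. This proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{theo:average}} \label{sec:end}

\subsection{Time averages and damping}

For $s>0$, let $\beta_s$ be the probability measure $\frac12 \cos \theta \, d\theta$ on the half circle $z = s e^{i\theta}$, $|\theta| \leqslant \pi/2$.

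\begin{lemme} \label{lem:hopf}
Let $U$ be unitary, $A$ be bounded and self-adjoint, and $\psi$ be a unit vector. For any positive integer $t$ and any $s>0$,
$$ \sum_{j=0}^{t-1} \langle U^{-j} A U^j \psi, \psi \rangle \leqslant \frac{2}{\pi s} \log \int \bigl\| ( U e^{zA})^t \psi \bigr\|^2 \, d\beta_s(z) .$$
\end{lemme}

\begin{proof}
The function $F(z) = \langle U^{-t} (U e^{zA})^t \psi, \psi \rangle$ is entire. We have $F(0) = 1$, and $F'(0)$ is the left hand side of the inequality. Furthermore $|F| \leqslant 1$ on the imaginary axis, because $e^{zA}$ is unitary there.

Consider the half disc $|z|<s$, $\re z >0$. Let $\phi$ be the bounded harmonic function on it which equals $0$ on the diameter and $\log \|(Ue^{zA})^t \psi\|$ on the half circle. By subharmonicity, $\log |F| \leqslant \phi$. Both sides vanish at $0$, so $F'(0)$ is at most the derivative of $\phi$ at $0$ in the real direction. By odd reflection and Poisson's formula, this derivative is
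$$ \frac{2}{\pi s} \int_{-\pi/2}^{\pi/2} \phi( s e^{i\theta}) \cos \theta \, d\theta = \frac{2}{\pi s} \int \log \| (Ue^{zA})^t \psi \|^2 \, d\beta_s(z) .$$
We conclude with Jensen's inequality.
\end{proof}

\subsection{End of the proof}

The norm of an observable $B$ compressed to $\Wi_k$ is at most $\sup |\sigma(B)| + o(1)$. So it suffices to treat a countable dense set of real symbols $a \in \Ci(\Si)$, stable under $a \mapsto -a$, and to prove the upper bound. The Anosov parameters form an open subset of a separable metric space. Therefore Theorem \ref{theo:average} follows from the next statement, applied to a sequence of $\ep$ tending to $0$.

\medskip
\noindent {\em Claim.} Let $B$ be a self-adjoint observable with symbol $a$, let $\ep>0$, and let $u_*$ be Anosov. There is a neighbourhood $\Ne'$ of $u_*$ such that, for almost every $u \in \Ne'$ and any $(t_k)$ with $t_k/\log k \rightarrow \infty$,
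$$ \limsup_{k \rightarrow \infty} \; \sup_{\psi \in \Wi_k, \; \|\psi\|=1} \langle B_{t_k} \psi, \psi \rangle \leqslant \int a \, d\mu_u + 4 \ep .$$

{\em Choice of the parameters.} Subtracting a constant, we assume that $\int a \, d\mu_{u_*} = 0$. Then $P(0) = P'(0) = 0$, and we choose $s \in (0,1)$ with $P(s) \leqslant \ep s/2$. By (\ref{eq:pressure}), we can next choose $T$ so large that Proposition \ref{prop:diag} applies and that $Z(0)$, $Z(s)$ and $C_0$ are at most $e^{\ep s T}$. Since $Z$ is convex,
$$ C_0 Z( \re z) \leqslant e^{2 \ep s T} \qquad \text{ on the support of } \beta_s .$$
Now $\Ne$ is determined. Let $\Ne'$ be a concentric ball of at most half the radius, on which $|\int a \, d\mu_u| \leqslant \ep$. Finally choose $K \geqslant \max(1,(3n+3)/(\ep s))$, and recall that $m = \lceil K \log k \rceil$ and $t = mT$. Set
$$ \Xi_k(u) = \int \int_{\Ko_0} \| V(u,z)^m c_x \|^2 \, d\nu(x) \, d\beta_s(z) .$$
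As $\nu(\Ko_0) = \bigo(k^n)$, Proposition \ref{prop:diag} gives
\begin{equation} \label{eq:local}
 \Esp_v \, \Xi_k(u+v) = \bigo \bigl( k^{3n} e^{2\ep s t} \bigr) \qquad \text{ uniformly in } u \in \Ne \cap \Cu .
\end{equation}

{\em Averaging over $u$.} Let $u'$ be defined like $u$ in (\ref{eq:random}), except that $\zeta_1, \ldots, \zeta_I$ are uniform in $[-1-\hb^{2/3}, 1+\hb^{2/3}]$. Take $u'$ independent of $v$. Each of the first $I$ coefficients of $u'+v$ has the constant density $\frac12 (1+\hb^{2/3})^{-1}$ on $[-1,1]$. So the law of $u$ is at most $(1+\hb^{2/3})^I \leqslant 2$ times the law of $u'+v$. Moreover, when $k$ is large, $u'+v \in \Ne'$ implies $u' \in \Ne$. By (\ref{eq:local}),
$$ \Esp \bigl( 1_{\Ne'}(u) \, \Xi_k(u) \bigr) \leqslant 2 \, \Esp \bigl( 1_{\Ne}(u') \, \Esp_v \, \Xi_k(u'+v) \bigr) = \bigo \bigl( k^{3n} e^{2\ep s t} \bigr) .$$
By Markov's inequality and the Borel-Cantelli lemma, almost every $u \in \Ne'$ satisfies
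\begin{equation} \label{eq:almost_sure}
 \Xi_k(u) \leqslant k^{3n+2} e^{2 \ep s t} \qquad \text{ for all large } k .
\end{equation}

{\em Conclusion.} Fix such a $u$, and let $\psi \in \Wi_k$ be a unit vector. In case (L), $\Wi_k$ is microlocalized in the interior of $\Ko_0$. So in both cases, Lemma \ref{lem:coherent} (i) gives
$$ \psi = \int_{\Ko_0} c_x c_x^* \psi \, d\nu + \bigo(\hb^\infty), \qquad \int |c_x^* \psi|^2 \, d\nu \leqslant 1 .$$
The norm of $V(u,z)^m = (U(u) e^{zA_u})^t$ is bounded by a power of $k$. By the Cauchy-Schwarz inequality and (\ref{eq:almost_sure}), for large $k$,
$$ \int \| ( U(u) e^{zA_u})^t \psi \|^2 \, d\beta_s(z) \leqslant k^{3n+3} e^{2\ep s t} .$$
Lemma \ref{lem:hopf} now gives
$$ \frac{1}{t} \sum_{j=0}^{t-1} \langle U(u)^{-j} A_u U(u)^j \psi, \psi \rangle \leqslant 2 \ep + \frac{(3n+3) \log k}{st} \leqslant 3 \ep .$$
The left hand side is $\langle B_t \psi, \psi \rangle + \bigo(\hb)$, uniformly in $\psi$. Indeed, $\Wi_k$ is invariant under the evolution, and on $\Wi_k$ the operator $B$ agrees up to $\bigo(\hb)$ with $T_k(a)$ in case (M), and with $\Op(\chi a)$ in case (L).

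Finally let $t_k/\log k \rightarrow \infty$. Cut $[0,t_k]$ into intervals of length $t$ and a remainder of relative length $o(1)$. By the invariance of $\Wi_k$, the previous bound applies to each of these intervals. So $\langle B_{t_k} \psi, \psi \rangle \leqslant 3\ep + o(1)$ uniformly in $\psi$. Since $\int a \, d\mu_u \geqslant -\ep$, this proves the claim and Theorem \ref{theo:average}. \qed

\begin{thebibliography}{99}

\bibitem{An} N. Anantharaman. Entropy and the localization of eigenfunctions. {\em Ann. of Math.} 168 (2008).

\bibitem{AnNo} N. Anantharaman and S. Nonnenmacher. Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold. {\em Ann. Inst. Fourier} 57 (2007).

\bibitem{Be} M. V. Berry. Semiclassical theory of spectral rigidity. {\em Proc. Roy. Soc. London A} 400 (1985).

\bibitem{BoGu} L. Boutet de Monvel and V. Guillemin. {\em The spectral theory of Toeplitz operators}. Ann. of Math. Studies 99, Princeton, 1981.

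\bibitem{Bo} R. Bowen. {\em Equilibrium states and the ergodic theory of Anosov diffeomorphisms}. Lecture Notes in Math. 470, Springer, 1975.

\bibitem{BoRu} R. Bowen and D. Ruelle. The ergodic theory of Axiom A flows. {\em Invent. Math.} 29 (1975).

\bibitem{Ch} L. Charles. Quantization of compact symplectic manifolds. {\em J. Geom. Anal.} 26 (2016).

\bibitem{ChGa} S. Chatterjee and J. Galkowski. Arbitrarily small perturbations of Dirichlet Laplacians are quantum unique ergodic. {\em J. Spectr. Theory} 8 (2018).

\bibitem{DJN} S. Dyatlov, L. Jin and S. Nonnenmacher. Control of eigenfunctions on surfaces of variable curvature. {\em J. Amer. Math. Soc.} 35 (2022).

\bibitem{EsNo} S. Eswarathasan and S. Nonnenmacher. Strong scarring of logarithmic quasimodes. {\em Ann. Inst. Fourier} 67 (2017).

\bibitem{EsRi} S. Eswarathasan and G. Rivi\`ere. Perturbation of the semiclassical Schr\"odinger equation on negatively curved surfaces. {\em J. Inst. Math. Jussieu} 16 (2017).

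\bibitem{FNB} F. Faure, S. Nonnenmacher and S. De Bi\`evre. Scarred eigenstates for quantum cat maps of minimal periods. {\em Comm. Math. Phys.} 239 (2003).

\bibitem{FaWe} F. Faure and T. Weich. Global normal form and asymptotic spectral gap for open partially expanding maps. {\em Comm. Math. Phys.} 356 (2017).

\bibitem{Go} L. Gossart. Flat traces for a random partially expanding map. {\em Ann. Henri Poincar\'e} 21 (2020).

\bibitem{InVo} M. Ingremeau and M. Vogel. Emergence of Gaussian fields in noisy quantum chaotic dynamics. Preprint, 2023.

\bibitem{KaHa} A. Katok and B. Hasselblatt. {\em Introduction to the modern theory of dynamical systems}. Cambridge, 1995.

\bibitem{Ke} D. Kelmer. Scarring on invariant manifolds for perturbed quantized hyperbolic toral automorphisms. {\em Comm. Math. Phys.} 276 (2007).

\bibitem{KuRu} P. Kurlberg and Z. Rudnick. Hecke theory and equidistribution for the quantization of linear maps of the torus. {\em Duke Math. J.} 103 (2000).

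\bibitem{Li} E. Lindenstrauss. Invariant measures and arithmetic quantum unique ergodicity. {\em Ann. of Math.} 163 (2006).

\bibitem{NoZw} S. Nonnenmacher and M. Zworski. Quantum decay rates in chaotic scattering. {\em Acta Math.} 203 (2009).

\bibitem{RuSa} Z. Rudnick and P. Sarnak. The behaviour of eigenstates of arithmetic hyperbolic manifolds. {\em Comm. Math. Phys.} 161 (1994).

\bibitem{SBT} D. Sutter, M. Berta and M. Tomamichel. Multivariate trace inequalities. {\em Comm. Math. Phys.} 352 (2017).

\bibitem{Ts} M. Tsujii. The error term of the prime orbit theorem for expanding semiflows. {\em Ergodic Theory Dynam. Systems} 38 (2018).

\bibitem{Ze} S. Zelditch. Index and dynamics of quantized contact transformations. {\em Ann. Inst. Fourier} 47 (1997).

\bibitem{Zw} M. Zworski. {\em Semiclassical analysis}. Graduate Studies in Math. 138, Amer. Math. Soc., 2012.

\end{thebibliography}

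\end{document}
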